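# Two-sided geometric symmetric Howe duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cautis and Kamnitzer constructed a categorical action of loop $\mathfrak{sl}_n$ on derived categories of Beilinson–Drinfeld convolution varieties. It categorifies one of the two commuting actions on $\operatorname{Sym}^N(\mathbb C^n\otimes\mathbb C^m)$. We obtain the whole duality. Their categories have semiorthogonal decompositions indexed by $\mathfrak{gl}_m$-weights, whose components are homotopy categories of singular Soergel bimodules. These components carry a categorical $\mathfrak{sl}_m$-action commuting with the $\mathfrak{sl}_n$-action. We also prove the Cautis–Kamnitzer conjecture on braid kernels, and extend the decomposition to nested Quot schemes of points on all smooth curves.

## 1. Introduction

We work over $\mathbb C$ and fix $m,N\ge1$. Let $\Lambda(n)$ be the set of $\mathbf k\in\mathbb Z_{\ge0}^n$ with sum $N$, and put
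$$Y_{\mathbf k}=\{\mathbb C[z]^m=L_0\subset\dots\subset L_n\subset\mathbb C(z)^m:\ zL_i\subset L_i,\ \dim L_i/L_{i-1}=k_i\}.$$
Let $\mathcal V_i$ be the bundle with fibre $L_i/L_0$. The group $\mathbb C^\times$ scales $z$ with weight 2. We write $D(-)$ for the equivariant bounded derived category of coherent sheaves and $\{1\}$ for its grading shift. When $\mathbf k'$ refines $\mathbf k$ there is a forgetful map $\pi:Y_{\mathbf k'}\to Y_{\mathbf k}$.

### Previous results

The main theorem of Cautis and Kamnitzer [CK, Thm 5.1] gives an $(L\mathfrak{gl}_n,\theta)$-action on $\bigoplus_{\mathbf k}D(Y_{\mathbf k})$. The finite generators $\mathsf E_i,\mathsf F_i$ are grading shifts of functors $\pi_*\pi^*$. A dimension count identifies the Grothendieck group over $\mathbb C(q)$ with $\operatorname{Sym}^N(\mathbb C^n\otimes\mathbb C^m)$ as a $U_q(\mathfrak{sl}_n)$-module [CK, Cor. 6.2]. No categorical $\mathfrak{sl}_m$-action is constructed there. The closest related results are the following.

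* Cautis–Koppensteiner [CKo] pass to the Kac–Moody presentation of this action and construct exotic t-structures. Cautis [Ca] lifts $(\mathfrak{sl}_n,\theta)$-actions to actions of the Khovanov–Lauda 2-category $\mathcal U(\mathfrak{sl}_n)$.
* Khovanov–Lauda–Sussan–Yonezawa [KLSY] and Webster [We] categorify symmetric Howe duality on other categories: modules over diagram algebras, constructible sheaves, and Gelfand–Tsetlin modules.
* Toda [To] and Marian–Neguţ [MN] decompose the derived category of the Quot scheme of points on a curve into derived categories of products of symmetric powers. This is the case $n=1$, where the $\mathfrak{sl}_n$-action is trivial. For nested Quot schemes there is a motivic formula of Monavari–Ricolfi [MR].

### New results

Let $W=S_N$ act on $R=\mathbb C[x_1,\dots,x_N]$, with $\deg x_i=2$. Let $W_{\mathbf k}$ be the Young subgroup and $R^{\mathbf k}$ its ring of invariants. Let $\mathcal S$ be the 2-category of singular Soergel bimodules [Wi]. Its category ${}_{\mathbf k}\mathcal S_{\mathbf l}$ consists of graded $(R^{\mathbf k},R^{\mathbf l})$-bimodules. They are the summands of finite sums of shifts of tensor products of induction and restriction bimodules for the inclusions $R^{\mathbf j}\subset R^{\mathbf j'}$.

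For integer vectors, write $a\prec b$ if the last nonzero entry of $b-a$ is positive. For $\mu\in\Lambda(m)$ define a line bundle on $Y_\mu$ by
$$\mathcal L_\mu=\bigotimes_{j=1}^m\det(\mathcal V_j/\mathcal V_{j-1})^{1-j}.$$

**Theorem A.** For all $m,n,N$ the following hold.

**(a)** There is a 2-functor $B\mapsto\mathcal K_B$ from $\mathcal S$ to Fourier–Mukai kernels which sends induction to $\pi^*$ and restriction to $\pi_*$. It is bijective on 2-morphisms.

**(b)** For $\mathbf k\in\Lambda(n)$ and $\mu\in\Lambda(m)$, the assignment $B\mapsto\mathcal K_B(\mathcal L_\mu)$ extends to a fully faithful functor
$$\Phi_\mu:K^b({}_{\mathbf k}\mathcal S_\mu)\to D(Y_{\mathbf k}).$$
The images $\mathcal D^m(\mathbf k,\mu)$, ordered by $\prec$, form a semiorthogonal decomposition
$$D(Y_{\mathbf k})=\langle\,\mathcal D^m(\mathbf k,\mu):\mu\in\Lambda(m)\,\rangle .$$

**(c)** The functors $\mathsf E_i,\mathsf F_i$ preserve the index $\mu$. On $\mathcal D=\bigoplus_{\mathbf k,\mu}\mathcal D^m(\mathbf k,\mu)$ they define an action of $\mathcal U(\mathfrak{sl}_n)$, and there is a commuting action of $\mathcal U(\mathfrak{sl}_m)$. There are equivalences $\mathcal D^m(\mathbf k,\mu)\simeq\mathcal D^n(\mu,\mathbf k)$ which turn this second action into the Cautis–Kamnitzer action for lattices of rank $n$.

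**(d)** The group $\bigoplus_{\mathbf k}K_0(D(Y_{\mathbf k}))=K_0(\mathcal D)$ is free over $\mathbb Z[q^{\pm1}]$, with a Kazhdan–Lusztig basis given by the images of indecomposable bimodules. Over $\mathbb C(q)$ it is the $U_q(\mathfrak{sl}_n)\otimes U_q(\mathfrak{sl}_m)$-module
$$\operatorname{Sym}_q^N(\mathbb C^n\otimes\mathbb C^m)=\bigoplus_\tau V^{(n)}_\tau\otimes V^{(m)}_\tau,$$
where $\tau$ runs over partitions of $N$ with at most $\min(m,n)$ rows. The category $\mathcal D$ has a filtration by thick subcategories, stable under both actions, whose subquotients categorify these summands.

As in [CK], the loop generators take no part in Howe duality, and we do not claim that they preserve $\mu$. The remark at the end of §4 explains why the weight decomposition cannot be orthogonal.

Where $z$ has distinct eigenvalues on $L_n/L_0$, a permutation $w\in S_n$ maps $Y_{\mathbf k}$ to $Y_{w\mathbf k}$ by keeping $L_n$ and reordering the blocks of eigenvalues. Let $Z_{w,\mathbf k}\subset Y_{\mathbf k}\times Y_{w\mathbf k}$ be the reduced closure of the graph. Let $\tilde w\in W$ be the corresponding block permutation. Let $\mathsf T'_w$ be the composite of the normalized Rickard complexes of [CK, §4.2] along a reduced word for $w$.

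**Theorem B** (Conjecture 7.2 of [CK])**.** The inverse of $\mathsf T'_w\mathbf 1_{\mathbf k}$ has kernel $\mathcal O_{Z_{w,\mathbf k}}\{\ell(\tilde w)\}$. Moreover, $Z_{w,\mathbf k}$ is Cohen–Macaulay.

The full flag case is due to Bezrukavnikov–Riche [BR], and we use it.

Finally, let $C$ be a smooth connected curve and $\mathcal E$ a vector bundle of rank $m$ on $C$. Let $Q_{\mathbf k}$ parametrize chains of rank $m$ bundles $\mathcal E=L_0\subset\dots\subset L_n$ with $L_i/L_{i-1}$ of length $k_i$. By duality this is the nested Quot scheme of points of $\mathcal E^\vee$. For a matrix $A=(a_{ij})$ put $C^{(A)}=\prod_{i,j}\operatorname{Sym}^{a_{ij}}C$.

**Theorem C.** There is a semiorthogonal decomposition
$$D^b(Q_{\mathbf k})=\langle D^b(C^{(A)})\rangle_A,$$
where $A$ runs over the $n\times m$ matrices of nonnegative integers with row sums $\mathbf k$. The subcategories generated by the terms with fixed column sums $\mu$ are preserved by all $\pi_*$ and $\pi^*$, hence by $\mathsf E_i$ and $\mathsf F_i$.

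These matrices index the monomial basis of $\operatorname{Sym}^N(\mathbb C^n\otimes\mathbb C^m)$. For $n=1$ the components are those of [To, MN].

Several ideas in the proofs are borrowed. Passing from coherent kernels to Soergel bimodules through regular elements follows Dodd [Do]. The filtration by line bundles in §4 is modelled on Bezrukavnikov's construction of exotic sheaves [Be]. Determinant twists like $\mathcal L_\mu$ occur in [To, MN].

## 2. Preliminaries

Pullbacks and pushforwards are derived. "Shift" means grading shift, and generated subcategories are closed under shifts. Put $\operatorname{HOM}(F,F')=\bigoplus_j\operatorname{Hom}(F,F'\{j\})$, and define $\operatorname{RHOM}$ and $\operatorname{END}$ likewise. CM means Cohen–Macaulay.

### 2.1. Geometry

Put $Y=Y_{(1^N)}$, $X=Y_{(N)}$, $d=mN$ and $\mathbb A_{\mathbf k}=\operatorname{Spec}R^{\mathbf k}$. Write $\pi_{\mathbf k}:Y\to Y_{\mathbf k}$ for the projection and $w_{\mathbf k}$ for the longest element of $W_{\mathbf k}$. If $W_{\mathbf k}=\langle s\rangle$ for a simple reflection $s$, we use the index $s$ in place of $\mathbf k$. Characteristic polynomials give projective maps $Y_{\mathbf k}\to\mathbb A_{\mathbf k}$.

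A $\mathbb C[z]$-linear map from a finite-dimensional module $M$ to $\mathbb C(z)^m/\mathbb C[z]^m$ is the same as a linear map $M\to\mathbb C^m$, by taking the sum of residues. Hence the frame bundle $P$ of $\mathcal V_1$ on $X$ is open in $\mathfrak g\times\operatorname{Hom}(\mathbb C^N,\mathbb C^m)$, where $\mathfrak g=\mathfrak{gl}_N$. Both maps $X\leftarrow P\to\mathfrak g$ are smooth, and
$$Y_{\mathbf k}\times_XP=\tilde{\mathfrak g}_{\mathbf k}\times_{\mathfrak g}P,\tag{1}$$
where $\tilde{\mathfrak g}_{\mathbf k}$ is the partial Grothendieck–Springer resolution. We use the following standard facts.

**(G1)** Each $Y_{\mathbf k}$ is smooth and connected of dimension $d$, and $\dim Y\times_XY=d$. The maps $\pi$ are projective and surjective, with
$$\pi_*\mathcal O_{Y_{\mathbf k'}}=\mathcal O_{Y_{\mathbf k}}\otimes_{R^{\mathbf k}}R^{\mathbf k'},\qquad \pi^!=\pi^*\{2\ell(w_{\mathbf k})-2\ell(w_{\mathbf k'})\}.$$
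See [CK, §3 and §5.1]. In particular $\pi_*$ and $\pi^*$ are biadjoint up to shift, and the identity is a direct summand of $\pi_*\pi^*$.

**(G2)** The map $Y\to\mathbb A^N$ is a tower of $\mathbb P^{m-1}$-bundles, since $L_j/L_{j-1}$ is an arbitrary line in $(z-x_j)^{-1}L_{j-1}/L_{j-1}$. Hence $R\Gamma(Y,\mathcal O)=R$, and by (G1), $R\Gamma(Y_{\mathbf k},\mathcal O)=R^{\mathbf k}$.

**(G3)** Let $U\subset X$ be the locus where $z$ acts as a regular (cyclic) operator. Its invariant subspaces correspond to monic factors of its characteristic polynomial. So the preimage of $U$ in $Y_{\mathbf k}$ is $U_{\mathbf k}=U\times_{\mathbb A_{(N)}}\mathbb A_{\mathbf k}$. The complement of $U_{\mathbf k}$ has codimension at least 2. Indeed, nonregular upper triangular matrices lie in the hyperplanes $x_i=x_j$, each of which also contains regular ones. The map $U\to\mathbb A_{(N)}$ has the section $\sigma:g(z)\mapsto g^{-1}\mathbb C[z]\oplus\mathbb C[z]^{m-1}$.

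### 2.2. Kernels

A *kernel* is an object of $D(Y_{\mathbf k}\times Y_{\mathbf l})$ supported set-theoretically on $Y_{\mathbf k}\times_XY_{\mathbf l}$. It acts from $D(Y_{\mathbf l})$ to $D(Y_{\mathbf k})$. We denote convolution by juxtaposition, and use $\pi_*,\pi^*$ also for the corresponding kernels. For $f=\pi_{\mathbf k}\times\pi_{\mathbf l}$ we have
$$f^*\mathcal K=\pi_{\mathbf k}^*\,\mathcal K\,\pi_{\mathbf l*},\qquad f_*\mathcal M=\pi_{\mathbf k*}\,\mathcal M\,\pi_{\mathbf l}^*.$$

Put $\Theta_{\mathbf k}=\pi_{\mathbf k}^*\pi_{\mathbf k*}$. The scheme $Y\times_{Y_{\mathbf k}}Y$ has the expected dimension, so $\Theta_{\mathbf k}$ is its structure sheaf. By (G1) and (G2), $\Gamma(\Theta_{\mathbf k})=R\otimes_{R^{\mathbf k}}R$. For a sequence $\underline s=(s_1,\dots,s_r)$ of simple reflections put $\Theta_{\underline s}=\Theta_{s_1}\cdots\Theta_{s_r}$.

For $w\in W$ let $Z_w\subset Y\times Y$ be the reduced closure of $\{(wy,y)\}$, and put $\nabla_w=\mathcal O_{Z_w}$. There is an exact sequence [CK, proof of Prop. 7.1]
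$$0\to\nabla_e\{-2\}\to\Theta_s\to\nabla_s\to0.\tag{2}$$
For $s=(i,i+1)$, each projection $Z_s\to Y$ is the blow-up of the smooth locus where $z$ is scalar on $\mathcal V_{i+1}/\mathcal V_{i-1}$. It therefore pushes $\mathcal O$ forward to $\mathcal O$, which gives
$$\pi_{s*}\nabla_s\cong\pi_{s*},\qquad\nabla_s\pi_s^*\cong\pi_s^*.\tag{3}$$

We use the theorem of Bezrukavnikov–Riche [BR, §2]:
$$Z_w\text{ is CM},\qquad\nabla_v\nabla_w\cong\nabla_{vw}\quad\text{if }\ell(vw)=\ell(v)+\ell(w).\tag{4}$$
They prove this on $\tilde{\mathfrak g}$. To transfer it to $Y$, consider the canonical section $1$ of $\nabla_v\nabla_w$. On $\tilde{\mathfrak g}$ it is a function on $Z_{vw}$. It is pulled back from $\tilde{\mathfrak g}$, because $Z_{vw}\to\tilde{\mathfrak g}$ is proper and birational. It is invertible over the regular locus, hence everywhere by codimension. So the canonical section induces the isomorphism.

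Now $\nabla_v\nabla_w$ is the pushforward of the structure sheaf of a derived fibre product over $\mathfrak g$. This object and its section commute with flat base change. Thus (1) gives (4) on $Y$, equivariantly.

By (3) and (4), $\nabla_w(\mathcal O_Y)=\mathcal O_Y$. Therefore
$$R\Gamma(\nabla_w)=R,\tag{5}$$
which is free on the generator $1$ for either action of $R$.

### 2.3. Passing to complexes

We use the usual stable ∞-categorical enhancements. For an additive category $\mathcal A$, exact functors out of $K^b(\mathcal A)$ are equivalent to additive functors out of $\mathcal A$ [BCKW, §7.4]. If the target objects involved have no negative Ext groups between them, their mapping spaces are discrete. In that case ordinary additive functors and natural transformations extend uniquely to $K^b(\mathcal A)$. The same holds in two variables.

By dévissage, the extension is fully faithful if the original functor is fully faithful and its values have no Ext groups in nonzero degrees.

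## 3. Kernels and Soergel bimodules

Call a kernel on $Y\times Y$ *good* if it lies in the smallest class containing all $\nabla_w\{j\}$ and closed under extensions and direct summands. No cohomological shifts are allowed. Call a kernel $\mathcal K$ on $Y_{\mathbf k}\times Y_{\mathbf l}$ good if $f^*\mathcal K$ is good.

**Lemma 1.** A nonzero good kernel is a globally generated CM sheaf of pure dimension $d$.

*Proof.* By (4) and (5), each $\nabla_w$ is a globally generated CM sheaf of dimension $d$ with no higher cohomology. This combination of properties passes to extensions and summands. That settles the case of $Y\times Y$.

In general, we claim that if $f^*\mathcal K$ is a sheaf then so is $\mathcal K$. The top cohomology sheaf commutes with pullback and $f$ is surjective, so $\mathcal K\in D^{\le0}$. Also $\mathcal K$ is a summand of $f_*f^*\mathcal K\in D^{\ge0}$. This proves the claim.

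For good $\mathcal K$, apply the claim to $\mathcal K$ and to $R\mathcal Hom(\mathcal K,\mathcal O)[d]$. Both are sheaves, so $\mathcal K$ is CM of pure codimension $d$.

By (G1), $\Gamma(f^*\mathcal K)=\Gamma(\mathcal K)\otimes_{R^{\mathbf k}\otimes R^{\mathbf l}}(R\otimes R)$. So the sections of $\mathcal K$ generate $f^*\mathcal K$. The cokernel of $\Gamma(\mathcal K)\otimes\mathcal O\to\mathcal K$ therefore has zero underived pullback. It vanishes because $f$ is surjective. ∎

A *word* is a convolution of kernels $\pi_*$ and $\pi^*$, possibly empty.

**Lemma 2.**

1. If $\underline s$ is a reduced expression for $w_{\mathbf k}$, then $\Theta_{\mathbf k}$ is a summand of $\Theta_{\underline s}$.
2. Every word from $\mathbf l$ to $\mathbf k$ is a summand of some $\pi_{\mathbf k*}\Theta_{\underline s}\pi_{\mathbf l}^*$.
3. Every word is good, and so is every $\Theta_{\mathbf k}\nabla_w$.

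*Proof.* If $sw>w$, then $\Theta_s\nabla_w$ is an extension of $\nabla_{sw}$ by $\nabla_w\{-2\}$, by (2) and (4). If $sw<w$, then $\Theta_s\nabla_w=\Theta_s\nabla_s\nabla_{sw}=\Theta_s\nabla_{sw}$ by (3). Hence left convolution with $\Theta_s$ preserves good kernels on $Y\times Y$.

(1) The sheaf $\Theta_{\underline s}$ is an iterated extension of shifts of sheaves $\nabla_u$. So it has no nonzero sections supported over the discriminant. Off the discriminant it is the sum of the structure sheaves of the graphs of all subexpressions of $\underline s$. It is therefore killed by the ideal of $Y\times_{Y_{\mathbf k}}Y$.

Its section $1$ thus defines a map $\phi:\Theta_{\mathbf k}\to\Theta_{\underline s}$. Exactly one subexpression has product $w_{\mathbf k}$, so $\phi$ is invertible at the generic point of $Z_{w_{\mathbf k}}$.

The reversed sequence $\underline s'$ is also a reduced expression for $w_{\mathbf k}$, and gives $\phi':\Theta_{\mathbf k}\to\Theta_{\underline s'}$. By (G1), the right adjoint kernels of $\Theta_{\mathbf k}$ and $\Theta_{\underline s'}$ are $\Theta_{\mathbf k}\{2r\}$ and $\Theta_{\underline s}\{2r\}$, where $r=\ell(w_{\mathbf k})$. Taking adjoints of $\phi'$ gives a degree zero map $\psi:\Theta_{\underline s}\to\Theta_{\mathbf k}$.

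Adjoint kernels are formed by duality, transposition and a twist. So $\psi$ is invertible at the same generic point. Thus $\psi\phi$ is a nonzero element of degree zero in $R\otimes_{R^{\mathbf k}}R$, that is, a nonzero scalar.

(2) Insert $\pi_{\mathbf j*}\pi_{\mathbf j}^*$ at every object $\mathbf j$ visited by the word, including its ends. By (G1) the word is a summand of the result. The result has the form $\pi_{\mathbf k*}\Theta_{\mathbf j_1}\cdots\Theta_{\mathbf j_t}\pi_{\mathbf l}^*$. Now use part 1.

(3) By parts 1 and 2, the pullback of a word to $Y\times Y$ is a summand of some $\Theta_{\underline s}$. Likewise $\Theta_{\mathbf k}\nabla_w$ is a summand of some $\Theta_{\underline s}\nabla_w$. Both are good by the first paragraph. ∎

**Proof of Theorem A(a).** Restriction of kernels to $U_{\mathbf k}\times U_{\mathbf l}$ is compatible with convolution.

For $B\in{}_{\mathbf k}\mathcal S_{\mathbf l}$, regard $\mathcal O_U\otimes_{R^W}B$ as a sheaf on $U_{\mathbf k}\times_UU_{\mathbf l}$. Since $B$ is free on each side, this construction turns tensor products into convolutions. By (G3) it sends induction and restriction to the restrictions of $\pi^*$ and $\pi_*$.

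This construction is bijective on morphisms. Indeed $\Gamma(U,\mathcal O)=R^W$, and $B,B'$ are finite free over $R^W$. So the $\mathcal O_U$-linear maps $\mathcal O_U\otimes B\to\mathcal O_U\otimes B'$ are exactly the $R^W$-linear maps $B\to B'$. Such a map is a morphism of kernels exactly when it commutes with $R^{\mathbf k}\otimes R^{\mathbf l}$.

It remains to show that restriction over $U$ is bijective on $\operatorname{HOM}(\mathcal K,\mathcal K')$ for words $\mathcal K,\mathcal K'$. The adjoint of a word is a shift of a word, and restriction respects adjunctions. So we may assume that $\mathcal K=\mathcal O_\Delta$, the structure sheaf of the diagonal of $Y_{\mathbf k}$.

Let $p$ be a point of $\Delta\setminus U_{\mathbf k}$. Its closure has dimension at most $d-2$. By Lemmas 1 and 2, $\mathcal K'_p$ is zero or has depth at least 2. The same then holds for $\mathcal Hom(\mathcal O_\Delta,\mathcal K')_p$. Hence sections of this sheaf on $\Delta$ extend uniquely from $U_{\mathbf k}$, as required.

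Thus words in bimodules and words in kernels form equivalent 2-categories. Passing to shifts, sums and summands proves (a). ∎

The proof gives an isomorphism, natural in $B$,
$$\mathcal K_B|_U\cong\mathcal O_U\otimes_{R^W}B.\tag{6}$$
All $\mathcal K_B$ are sheaves. By §2.3, the 2-functor therefore extends to bounded complexes of bimodules, compatibly with convolution.

## 4. The duality

For $a\in\{0,\dots,m-1\}^N$ put $\mathcal O(a)=\bigotimes_i(\mathcal V_i/\mathcal V_{i-1})^{-a_i}$ on $Y$. By (G2) and the projective bundle theorem, these line bundles generate $D(Y)$, and
$$\operatorname{RHOM}(\mathcal O(b),\mathcal O(a))=\begin{cases}R&a=b,\\0&a\prec b.\end{cases}\tag{7}$$
For the vanishing, push down the tower to the last position where $a$ and $b$ differ. There the fibre degree lies between $1-m$ and $-1$.

The *content* $c(a)\in\Lambda(m)$ has $j$-th entry $\#\{i:a_i=j-1\}$. Put $\lambda_\mu=(0^{\mu_1},1^{\mu_2},\dots,(m-1)^{\mu_m})$, so that $\pi_\mu^*\mathcal L_\mu=\mathcal O(\lambda_\mu)$. Directly from the definition of $\prec$,
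$$c(a)\preceq\mu\text{ and }a\ne\lambda_\mu\quad\Longrightarrow\quad a\prec\lambda_\mu.\tag{8}$$
Let $\mathcal C_{\prec\mu}\subset D(Y)$ be the thick subcategory generated by the $\mathcal O(a)$ with $c(a)\prec\mu$.

**Lemma 3.** If $c(a)=\mu$, then $\Theta_s\mathcal O(a)$ is an iterated extension of objects of $\mathcal C_{\prec\mu}$ and exactly two further terms. These are a shift of $\mathcal O(a)$ and a shift of $\mathcal O(sa)$, both in cohomological degree zero. In particular, each $\mathcal C_{\prec\mu}$ is stable under every $\Theta_s$.

*Proof.* Let $s=(i,i+1)$, $\beta=\epsilon_i-\epsilon_{i+1}$ and $t=a_i-a_{i+1}$, so that $sa=a-t\beta$. Let $p:\mathbb P\to Y_s$ be the bundle of lines in $\mathcal V_{i+1}/\mathcal V_{i-1}$. The same formula defines $\mathcal O(b)$ on $\mathbb P$ for all $b\in\mathbb Z^N$.

The variety $Y$ is the divisor in $\mathbb P$ on which $z:\mathcal V_i/\mathcal V_{i-1}\to(\mathcal V_{i+1}/\mathcal V_i)\{2\}$ vanishes. Hence
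$$\Theta_s\mathcal O(a)=\operatorname{Cone}\big(\pi_s^*p_*\mathcal O(a-\beta)\{-2\}\to\pi_s^*p_*\mathcal O(a)\big).$$
By the cohomology of a $\mathbb P^1$-bundle, $\pi_s^*p_*\mathcal O(a)$ has a filtration with terms

* $\mathcal O(a-j\beta)$ for $0\le j\le t$, if $t\ge0$;
* $\mathcal O(a+j\beta)[-1]$ for $0<j<-t$, if $t<0$.

Apply this also to $a-\beta$, which has fibre degree $t-2$. All weights in the cone lie on the segment from $a$ to $sa$. The endpoints contribute

* $\mathcal O(a)$ and $\mathcal O(sa)$, if $t>0$;
* $\mathcal O(a)$ and $\mathcal O(a)\{-2\}$, if $t=0$;
* $\mathcal O(a)\{-2\}$ and $\mathcal O(sa)\{-2\}$, if $t<0$.

At an interior point of the segment, the multiplicity of $\max(a_i,a_{i+1})$ drops and the multiplicities of larger values are unchanged. So the content there is $\prec\mu$. ∎

Write $\Phi_\mu(B)=\mathcal K_B(\mathcal L_\mu)$.

**Proposition 4.** Let $B\in{}_{\mathbf k}\mathcal S_\mu$ and $B'\in{}_{\mathbf k}\mathcal S_\nu$. If $\nu\prec\mu$, then $\operatorname{RHOM}(\Phi_\mu B,\Phi_\nu B')=0$. If $\nu=\mu$, then $\Phi_\mu$ induces an isomorphism
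$$\operatorname{HOM}(B,B')\xrightarrow{\sim}\operatorname{RHOM}(\Phi_\mu B,\Phi_\mu B').$$

*Proof.* The assertions pass to sums, shifts and summands. The bimodule $B$ is a summand of $M\otimes_RR$, where $M=B\otimes_{R^\mu}R$ and the last factor is $R$ viewed as an $(R,R^\mu)$-bimodule. Move $M$ to the other side by adjunction, which the 2-functor respects. This reduces us to $\mathbf k=(1^N)$ and $B=R$.

By Lemma 2(2) and Theorem A(a), we may also take $B'$ to be $B_{\underline s}=R\otimes_{R^{s_1}}R\otimes\cdots\otimes_{R^{s_r}}R$, viewed as an $(R,R^\nu)$-bimodule. We must then compute
$$H=\operatorname{RHOM}\big(\mathcal O(\lambda_\mu),\Theta_{\underline s}\mathcal O(\lambda_\nu)\big).$$
By (7) and (8), $\operatorname{RHOM}(\mathcal O(\lambda_\mu),-)$ kills $\mathcal C_{\prec\mu}$ and every $\mathcal O(w\lambda_\mu)$ with $w\notin W_\mu$. If $\nu\prec\mu$, Lemma 3 gives $H=0$.

Let $\nu=\mu$. By Lemma 3, $\Theta_{\underline s}\mathcal O(\lambda_\mu)$ is an iterated extension of objects of $\mathcal C_{\prec\mu}$ and shifts of the line bundles $\mathcal O(s_1^{e_1}\cdots s_r^{e_r}\lambda_\mu)$, one for each $e\in\{0,1\}^r$. So $H$ is a free $R$-module in cohomological degree zero, of rank
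$$h=\#\{e:s_1^{e_1}\cdots s_r^{e_r}\in W_\mu\}.$$

The module $H'=\operatorname{HOM}_{R\otimes R^\mu}(R,B_{\underline s})$ also has rank $h$. Indeed, over $\operatorname{Frac}R$ the bimodule $B_{\underline s}$ is a sum of one-dimensional bimodules, with right actions twisted by the elements $s_1^{e_1}\cdots s_r^{e_r}$. Such a twist is trivial on $R^\mu$ exactly when the element lies in $W_\mu$.

By (6), pulling back along the section $\sigma$ of (G3) sends $\Phi_\mu(B')$ to $B'\otimes_{R^\mu}\sigma^*\mathcal L_\mu$, naturally in $B'$. The $R^\mu$-module $\sigma^*\mathcal L_\mu$ is free of rank one. We obtain $R$-linear maps
$$H'\xrightarrow{\Phi}H\xrightarrow{\rho}\operatorname{HOM}_R(R,B_{\underline s})$$
whose composite is the inclusion. Hence $\Phi$ is injective. Its cokernel is torsion, because the ranks agree.

Given $u\in H$, choose $0\ne g\in R$ and $v\in H'$ with $gu=\Phi(v)$. Then $g\rho(u)=v$ commutes with $R^\mu$. As $B_{\underline s}$ is torsion-free, $\rho(u)$ also commutes with $R^\mu$, so $\rho(u)\in H'$. Now $g(u-\Phi\rho(u))=0$ and $H$ is free. Hence $u=\Phi\rho(u)$. ∎

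**Proof of Theorem A(b).** Proposition 4 and §2.3 give full faithfulness and semiorthogonality. The categories $K^b({}_{\mathbf k}\mathcal S_\mu)$ are idempotent complete. So the triangulated subcategory generated by this finite semiorthogonal sequence is thick. We show that it is everything.

First take $\mathbf k=(1^N)$. The generated subcategory is stable under all $\Theta_s$. Assume by induction that it contains $\mathcal C_{\prec\mu}$. It contains $\mathcal O(\lambda_\mu)$. By Lemma 3, if it contains $\mathcal O(a)$ with $c(a)=\mu$, then it contains $\mathcal O(sa)$. So it contains every $\mathcal O(a)$ of content $\mu$. By induction it is all of $D(Y)$.

For general $\mathbf k$, each $F\in D(Y_{\mathbf k})$ is a summand of $\pi_{\mathbf k*}\pi_{\mathbf k}^*F$. The functor $\pi_{\mathbf k*}$ sends $\mathcal D^m((1^N),\mu)$ into $\mathcal D^m(\mathbf k,\mu)$, which finishes the proof. ∎

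**Proof of Theorem A(c).** For $M\in{}_{\mathbf k'}\mathcal S_{\mathbf k}$ there is an isomorphism
$$\mathcal K_M\circ\Phi_\mu\cong\Phi_\mu\circ(M\otimes-).\tag{9}$$
It is natural in $M$ and compatible with composition. On bimodules this follows from (a), and it extends to complexes by §2.3 and Proposition 4.

The equivariant flag 2-representation of Khovanov–Lauda is a 2-functor $\mathcal U(\mathfrak{sl}_n)\to\mathcal S$ ([KL, §6]; see also [MSV] and [HRW, Prop. 2.18]). It sends the generators to shifts of the bimodules $R^{(\dots,k_i-1,1,k_{i+1},\dots)}$. We normalize the shifts as in [CK]. The kernels of these bimodules are then $\mathsf E_i$ and $\mathsf F_i$. By (9) they preserve $\mu$ and act on $\bigoplus K^b({}_{\mathbf k}\mathcal S_\mu)$ by left tensor product.

All our rings are commutative, so exchanging the two sides of a bimodule gives equivalences $M\mapsto{}^tM$ from ${}_{\mathbf k}\mathcal S_{\mathbf l}$ to ${}_{\mathbf l}\mathcal S_{\mathbf k}$. Let a 1-morphism of $\mathcal U(\mathfrak{sl}_m)$ with image $M'\in{}_{\mu'}\mathcal S_\mu$ act by $B\mapsto B\otimes_{R^\mu}{}^tM'$, and likewise for 2-morphisms. This defines the second action.

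The two actions commute through the associativity isomorphism, which is natural in the 2-morphisms of both. Finally, $B\mapsto{}^tB$ exchanges the two actions. Together with (b) for ranks $m$ and $n$, it gives $\mathcal D^m(\mathbf k,\mu)\simeq\mathcal D^n(\mu,\mathbf k)$. ∎

**Proof of Theorem A(d).** Let $\mathcal H$ be the Hecke algebra of $W$, with Kazhdan–Lusztig basis $\{b_w\}$. We use Williamson's theorem [Wi]. Up to shift, the indecomposables $B_p$ of ${}_{\mathbf k}\mathcal S_\mu$ are indexed by the double cosets $p\in W_{\mathbf k}\backslash W/W_\mu$. The split Grothendieck group is $b_{w_{\mathbf k}}\mathcal H\cap\mathcal Hb_{w_\mu}$, and tensor product induces the product of the Schur algebroid. Suitably shifted, $B_p$ has class $b_{p_+}$, where $p_+$ is the longest element of $p$.

With (b), this gives the integral statement.

Over $\mathbb C(q)$ we have $\mathcal H=\bigoplus_\tau S^\tau\otimes(S^\tau)^*$, where the $S^\tau$ are the irreducible modules. Both actions factor through the standard maps to $q$-Schur algebras [MSV]. By quantum Schur–Weyl duality, $\bigoplus_{\mathbf k\in\Lambda(n)}b_{w_{\mathbf k}}S^\tau$ is $V_\tau^{(n)}$, and it is zero if $\tau$ has more than $n$ rows. The same holds on the right for $m$. This gives the decomposition.

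Order the partitions as $\tau_1,\tau_2,\dots$ so that, for each $j$, the $b_w$ in the two-sided cells of $\tau_1,\dots,\tau_j$ span an ideal $\mathcal H_j$. In type A we have $\mathcal H_j/\mathcal H_{j-1}=S^{\tau_j}\otimes(S^{\tau_j})^*$ over $\mathbb C(q)$. The $B_p$ with $b_{p_+}\in\mathcal H_j$ span an additive subcategory stable under both actions. The homotopy categories of these subcategories give the filtration. ∎

**Remark.** The category $D(Y_{\mathbf k})$ has no nontrivial shift-stable orthogonal decomposition. The summand containing the indecomposable object $\mathcal O$ contains the skyscrapers at all fixed points, and every nonzero equivariant object has a fixed point in its support. So the $\mathfrak{gl}_m$-weight spaces cannot be orthogonal.

One can still compose the $\mathfrak{sl}_m$-functors with the projections to and inclusions of the components. This gives endofunctors of $D(Y_{\mathbf k})$ itself. They commute with $\mathsf E_i$ and $\mathsf F_i$, because a functor preserving all components commutes with the projections.

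## 5. Proof of Theorem B

The Rickard complexes of singular Soergel bimodules are defined in [HRW, Def. 2.23]. For blocks of sizes $a$ and $b$, the complex begins in degree zero with the bimodule that merges and then splits the two blocks. The kernel of that bimodule is $\pi^*\pi_*\{ab\}$.

Our 2-functor sends these complexes to the $\mathsf T'_i$ of [CK]. Indeed, the terms agree, and the differentials remain nonzero by Theorem A(a). Nonzero differentials between these terms are unique up to scalars [CK, §4.2].

Rickard complexes satisfy the fork-slide relations ([HRW, §2], following Prop. 2.25). These say that merging two adjacent strands and then crossing a third is homotopy equivalent to crossing both strands and then merging them. Apply this repeatedly along a reduced word for $w$. With $\mathbf l=w\mathbf k$ we obtain
$$\mathsf T'_w\,\pi_{\mathbf k*}\cong\pi_{\mathbf l*}\,\mathsf T'_{\tilde w}.$$
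The cabled word is reduced, because any two strands cross at most once.

On $Y$ we have $(\mathsf T'_s)^{-1}=\nabla_s\{1\}$ by [CK, Prop. 7.1]. So (4) gives $(\mathsf T'_{\tilde w})^{-1}=\nabla_v\{\ell(\tilde w)\}$, where $v=\tilde w^{-1}$. Put $\mathcal G=(\mathsf T'_w)^{-1}\{-\ell(\tilde w)\}$, a kernel on $Y_{\mathbf k}\times Y_{\mathbf l}$. Then
$$\mathcal G\,\pi_{\mathbf l*}\cong\pi_{\mathbf k*}\nabla_v.\tag{10}$$
We must show that $\mathcal G\cong\mathcal O_Z$, where $Z=Z_{w,\mathbf k}=f(Z_v)$.

Composing (10) with $\pi_{\mathbf k}^*$ on the left gives $f^*\mathcal G\cong\Theta_{\mathbf k}\nabla_v$. By Lemmas 1 and 2, $\mathcal G$ is a globally generated CM sheaf.

Composing (10) with $\pi_{\mathbf l}^*$ on the right gives
$$\mathcal G\otimes_{R^{\mathbf l}}R\cong f_*\mathcal O_{Z_v}.\tag{11}$$
So $\mathcal G$ is a summand of $f_*\mathcal O_{Z_v}$. Since $Z_v$ is integral and dominates $Z$, the sheaf $\mathcal G$ is a torsion-free $\mathcal O_Z$-module.

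Taking sections in (11) and using (5) gives $\Gamma(\mathcal G)\otimes_{R^{\mathbf l}}R\cong R$ as graded $R^{\mathbf l}$-modules. Thus $\Gamma(\mathcal G)$ is graded free. Comparing Hilbert series, it has a single generator, of degree zero.

By global generation, this generator defines an equivariant surjection $\mathcal O_Z\to\mathcal G$. As $Z$ is integral and $\mathcal G$ is nonzero and torsion-free, the surjection is an isomorphism. In particular $Z$ is CM. ∎

## 6. Proof of Theorem C

Let $A$ have row sums $\mathbf k$ and column sums $\mu$. Reading its entries by rows gives a refinement $\mathbf r$ of $\mathbf k$. Reading them by columns gives a refinement $\mathbf c$ of $\mu$. Let $Z_A\subset Q_{\mathbf r}\times Q_{\mathbf c}$ be the graph closure for this reordering of blocks. It has projective maps $g:Z_A\to Q_{\mathbf k}$ and $h:Z_A\to C^{(A)}$.

Define $\mathcal L_\mu$ on $Q_\mu$ as before, with $\mathcal V_j=\Gamma(C,L_j/L_0)$, and pull it back to $Z_A$. Our functors are
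$$\Psi_A:D^b(C^{(A)})\to D^b(Q_{\mathbf k}),\qquad\Psi_A(F)=g_*(\mathcal L_\mu\otimes h^*F).$$

Let $w_A\in W$ be the block permutation from $\mathbf c$ to $\mathbf r$. The elements $w_A$ are exactly the minimal representatives of $W_{\mathbf k}\backslash W/W_\mu$. Order the matrices first by their column sums under $\prec$, and then by a linear extension of the reverse Bruhat order on the $w_A$.

**Lemma 5.** Let $C=\mathbb A^1$ and let $\mathcal E$ be trivial. Put $\mathcal G_A=\Psi_A(\mathcal O)$. Then
$$\operatorname{RHOM}(\mathcal G_A,\mathcal G_{A'})=0\ \text{ for }A'<A,\qquad\operatorname{RHOM}(\mathcal G_A,\mathcal G_A)=R^{\mathbf r}=\mathcal O(C^{(A)}).$$
The $\mathcal G_A$ with column sums $\mu$ generate $\mathcal D^m(\mathbf k,\mu)$ as a thick subcategory.

*Proof.* For $x\in W$ let $\mathsf N_x$ be the Rouquier complex obtained by tensoring the complexes $[R\{-2\}\to R\otimes_{R^s}R]$, in degrees $-1$ and $0$, along a reduced word. It is invertible, and its kernel is $\nabla_x$ by (2) and (4).

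Libedinsky and Williamson [LW, Thm 1.1] prove that $\operatorname{RHOM}(\mathsf N_{v^{-1}}^{-1},\mathsf N_u)=0$ for $v\ne u$. The complex $\mathsf N_x$ lies in the triangulated subcategory generated by the $\mathsf N_{v^{-1}}^{-1}$ with $v\le x$. Hence
$$\operatorname{RHOM}(\mathsf N_x,\mathsf N_u)=0\ \text{ unless }u\le x,\qquad\operatorname{RHOM}(\mathsf N_x,\mathsf N_x)=R.\tag{12}$$

Rouquier complexes satisfy the analogues of (2), (3) and the product formula in (4). So the first paragraph of the proof of Lemma 2 applies to them, on either side. This has two consequences:

* The $\mathsf N_x$ generate $K^b({}_{(1^N)}\mathcal S_{(1^N)})$ as a thick subcategory.
* By Lemma 2(1), $R\otimes_{R^{\mathbf k}}\mathsf N_y\otimes_{R^\mu}R$ is a summand of an iterated extension of shifts of complexes $\mathsf N_u$ with $u\in W_{\mathbf k}yW_\mu$.

Put $\mathcal P_x=\pi_{\mathbf k*}\nabla_x\mathcal O(\lambda_\mu)$. This is $\Phi_\mu$ applied to $\mathsf N_x$, viewed as a complex of $(R^{\mathbf k},R^\mu)$-bimodules. These objects generate $\mathcal D^m(\mathbf k,\mu)$ as a thick subcategory. By (3) and (4), $\mathcal P_x$ depends only on the double coset of $x$.

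By (10) and Theorem B, $\pi_{\mathbf r*}\nabla_{w_A}\cong\mathcal O_{Z_A}\pi_{\mathbf c*}$. With (G1), this shows that $\mathcal P_{w_A}$ is a finite sum of shifts of $\mathcal G_A$. This proves the generation statement. The vanishing for different column sums now follows from Theorem A(b).

For equal column sums put $x=w_A$ and $y=w_{A'}$. By Theorem A(b) and adjunction, up to shift,
$$\operatorname{RHOM}(\mathcal P_x,\mathcal P_y)=\operatorname{RHOM}(\mathsf N_x,\ R\otimes_{R^{\mathbf k}}\mathsf N_y\otimes_{R^\mu}R).$$
Every $u\in W_{\mathbf k}yW_\mu$ satisfies $u\ge y$. By (12), this complex vanishes unless $y\le x$. For $x=y$ it is a finite projective $R$-module in degree zero. So $\mathcal G_A$ has no self-extensions in nonzero degrees, and $\operatorname{END}(\mathcal G_A)$ is finite and torsion-free over $R^W$.

It remains to identify this algebra. Base change along $R^{\mathbf k}\to\operatorname{Frac}R$. Then $Y_{\mathbf k}$ becomes $(\mathbb P^{m-1})^N$, and $\mathcal G_A$ becomes
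$$\bigoplus_{u\in W_{\mathbf k}/W_{\mathbf r}}\mathcal O(ux\lambda_\mu).$$
The stabilizer of $x\lambda_\mu$ in $W_{\mathbf k}$ is $W_{\mathbf r}$. So the summands have distinct multidegrees with the same total degree, and there are no maps between different summands.

Hence the natural map $R^{\mathbf r}\to\operatorname{END}(\mathcal G_A)$ is generically an isomorphism. So $\operatorname{END}(\mathcal G_A)$ is a finite extension of $R^{\mathbf r}$ inside its fraction field. It equals $R^{\mathbf r}$ by normality. ∎

Now let $C$ and $\mathcal E$ be arbitrary, and put $\Sigma=\operatorname{Sym}^NC$. The varieties $Q_{\mathbf k}$ are smooth and projective over $\Sigma$, and the $C^{(A)}$ are finite over $\Sigma$. Here smoothness is over $\mathbb C$, and it also holds for the $C^{(A)}$. So $\Psi_A$ has left and right adjoints $\Psi_A^L$ and $\Psi_A^R$. These functors and their adjunction maps commute with étale base change on $\Sigma$.

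*Charts.* Given a divisor $\delta\in\Sigma$, choose an affine open $C'\supset\delta$ on which $\mathcal E$ is trivial, together with an étale map $z:C'\to\mathbb A^1$ separating the points of $\delta$. Choose an affine neighbourhood $\Sigma'$ of $\delta$ consisting of divisors in $C'$ on which $z$ is a closed embedding. The induced map $\Sigma'\to\mathbb A_{(N)}$ is étale.

A family of chains with total divisor $\delta'$ is a chain of submodules of $\mathcal E(\delta')/\mathcal E$. Over $\Sigma'$, the coordinate $z$ identifies this module with its counterpart on $\mathbb A^1$. Graph closures commute with étale base change. So over $\Sigma'$ all our varieties, maps and line bundles are pulled back from the setting of Lemma 5.

*Full faithfulness and semiorthogonality.* We need the unit $\mathrm{id}\to\Psi_A^R\Psi_A$ to be invertible, and $\Psi_A^R\Psi_{A'}=0$ for $A'<A$. Both conditions can be checked over each $\Sigma'$. There each $C^{(A)}$ is smooth and affine, so $\mathcal O$ generates its derived category as a thick subcategory. Moreover,
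$$R\Gamma(\Psi_A^R\Psi_{A'}\mathcal O)=\operatorname{RHOM}(\mathcal G_A,\mathcal G_{A'})\otimes_{R^W}\mathcal O(\Sigma').$$
Both conditions now follow from Lemma 5.

*Generation.* The images are admissible, so it suffices to show that an object $F$ killed by all $\Psi_A^R$ is zero. By Lemma 5 and Theorem A(b), the thick subcategory generated by the $\mathcal G_A$ contains all powers of an equivariant ample line bundle on $Y_{\mathbf k}$. This bundle remains ample after the affine base change to $\Sigma'$. The object $F|_{\Sigma'}$ is right orthogonal to all its powers, so it is zero.

*Stability.* An object lies in the subcategory with column sums $\mu$ exactly when two conditions hold. It is killed by the $\Psi_A^R$ with column sums $\succ\mu$, and it is killed by the $\Psi_A^L$ with column sums $\prec\mu$. These conditions are local on $\Sigma$. Over $\Sigma'$, the subcategory is generated by the pullback of $\mathcal D^m(\mathbf k,\mu)$. It is therefore preserved by $\pi_*$ and $\pi^*$, by (9). ∎
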